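\documentclass{amsart}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\Div}{Div}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fP}{\mathfrak{P}}

\begin{document}
\title{A gap in the growth of multigraded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a finitely generated domain over an arbitrary field, graded by $\ZZ^r$ with support of rank $r$. We prove that $A$ grows like $k^r$, like $k^{r+1}$, or at least like $k^{r+2}$. The homogeneous components may be infinite dimensional. In particular, a domain that admits a nontrivial $\ZZ$-grading cannot have Gelfand--Kirillov dimension strictly between $2$ and $3$. This extends the gap conjectured by Artin and Stafford and proved by Smoktunowicz to gradings with degrees of both signs and to gradings of every rank.
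\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an associative algebra over a field $K$, generated by a finite dimensional subspace $V$ containing $1$. Write $V^k$ for the span of all products of $k$ elements of $V$. The function $f(k)=\dim V^k$ is the \emph{growth function} of $A$, and $\GK A=\limsup\log f(k)/\log k$ is its \emph{Gelfand--Kirillov dimension}. If $A$ is not finitely generated, one takes the supremum over its finitely generated subalgebras. For commutative algebras this dimension is an integer or infinite. In general it is $0$, $1$ or at least $2$ by Bergman's gap theorem, and every real value at least $2$ occurs; see~\cite[Chapter 2]{KL}.

Domains are expected to be more rigid. It is a well-known open problem whether a domain can have Gelfand--Kirillov dimension strictly between $2$ and $3$. M.~Artin and J.~T.~Stafford~\cite{AS} studied domains graded by the nonnegative integers with finite dimensional components. They related those of dimension $2$ to automorphisms of algebraic curves, excluded the interval $(2,11/5)$, and conjectured that the whole interval $(2,3)$ is excluded. A.~Smoktunowicz~\cite{Sm} proved their conjecture.

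A related line of work measures how much a finite dimensional subspace of a division algebra expands when it is multiplied by a fixed subspace. Inequalities of this kind define the lower transcendence degree of J.~J.~Zhang~\cite{Zh}. J.~P.~Bell~\cite{Be} used a variant of this invariant to bound the subfields of the quotient division algebra of a domain.

The aim of this work is to establish the gap for every domain that has a nontrivial grading by integers, and to find its counterpart for gradings of higher rank. Let $A$ be a finitely generated domain graded by $\ZZ^r$, and suppose that the degrees which occur generate $\ZZ^r$. Our main result, Theorem~\ref{main}, says that one of the following holds:
\[
f(k)\asymp k^r,\qquad f(k)\asymp k^{r+1},\qquad f(k)\geqslant ck^{r+2}\ \text{ for some $c>0$ and all $k$}.
\]
Thus $\GK A\in\{r,r+1\}\cup[r+2,\infty]$. No positivity is required of the grading, and no finiteness of its components. For $r=0$ this is Bergman's gap for domains. For $r=1$ it contains Smoktunowicz's theorem and also covers, for example, skew Laurent polynomial rings over arbitrary domains. We do not settle the question about the interval $(2,3)$ for domains that admit no nontrivial $\ZZ$-grading.

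Section 2 fixes the notation and lists the results that we quote. In Section 3 we prove an isoperimetric inequality in division algebras. The minimal pairs used there, the action of left multiplication on them, and the quotient by a generic linear matrix are adapted from the work of I.~Vorotnikov, N.~Glebskii, A.~Shipova and I.~Afanasev on the length of matrix algebras~\cite[Sections 3 and 4]{VGSA}. We combine them with a count of parameters.

In Section 4 we show that, if the third alternative fails, then the fractions of degree zero form a division algebra that is finite over $K$ or over the function field of a curve. As in~\cite{AS}, the growth is then governed by divisors on the curve. In our setting, however, the presence of a curve does not by itself bound the growth, because poles can accumulate in three different ways. In Section 5 we prove that each of them forces growth at least $k^{r+2}$. Section 6 contains the main theorem and examples of the three phenomena.

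\section{Background information}

All algebras are associative with unity. Dimensions and tensor products are over $K$ unless another field is indicated. We write $f\asymp g$ if $f/g$ lies between two positive constants. The letters $c$, $C$, with or without indices, denote positive constants independent of $k$.

Throughout, $A=\bigoplus_{\gamma\in\Gamma}A_\gamma$ is a domain graded by $\Gamma=\ZZ^r$. It is generated by nonzero homogeneous elements $v_1,\ldots,v_m$, called \emph{letters}, whose degrees generate $\Gamma$. A \emph{word} is a product of letters. We take for $V$ the span of $1$ and the letters; the statements to be proved do not depend on this choice. The space $V^k\cap A_\gamma$ is spanned by the words of degree $\gamma$ and length at most $k$, and it is nonzero for only $O(k^r)$ values of $\gamma$.

\begin{lemma}\label{spread}
Suppose that for every large $k$ there is $\gamma$ with $\dim(V^{Ck}\cap A_\gamma)\geqslant ck^s$. Then $f(k)\geqslant c'k^{r+s}$ for all $k\geqslant1$.
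\end{lemma}

\begin{proof}
We may assume that $v_1,\ldots,v_r$ have linearly independent degrees. Multiplying the given space by the words $v_1^{i_1}\cdots v_r^{i_r}$ with $1\leqslant i_j\leqslant k$, we get $k^r$ spaces of the same dimension in different components. Hence $f((C+r)k)\geqslant ck^{r+s}$. It remains to note that $f$ is nondecreasing.
\end{proof}

{\bf Definition.} The algebra $A$ is \emph{slow} if $\liminf f(k)/k^{r+2}=0$.

\smallskip
A slow algebra contains no free subalgebra on two generators. It is therefore a left and right Ore domain~\cite[Proposition 4.13]{KL}. Taking homogeneous components in the Ore condition shows that the nonzero homogeneous elements form an Ore set. Inverting them gives a graded algebra
\[
Q=\bigoplus_{\gamma\in\Gamma}Q_\gamma
\]
in which every nonzero homogeneous element is invertible. Then $E=Q_0$ is a division algebra, and $Q_\gamma=Eg=gE$ for any nonzero $g\in Q_\gamma$.

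We shall use the following form of the noncommutative rank theorem. It goes back to~\cite{FR}; a proof of this formulation is given in~\cite[Theorem 2.2]{VGSA}.

\begin{theorem}\label{ncrank}
Let $K$ be infinite, and let $\mathcal B$ be a space of linear maps between finite dimensional spaces $L$ and $N$. Suppose that $\dim\mathcal BX\geqslant\dim X$ for every subspace $X\subseteq L$. Then for some $q\geqslant1$ there is a $q\times q$ matrix with entries in $\mathcal B$ that defines an injective map $L^q\to N^q$.
\end{theorem}

We also need Posner's theorem: a domain satisfying a polynomial identity (a \emph{PI} domain) has a quotient division algebra that is finite dimensional over its center~\cite[Section 13.6]{MR}.

Finally, we recall some facts on maximal orders~\cite[Sections 18 and 22]{Re}. Let $O$ be a discrete valuation ring, and let $\cO$, $\cO'$ be maximal $O$-orders in a central simple algebra over the fraction field of $O$. By a \emph{lattice} we always mean a finitely generated $O$-submodule of full rank. Every lattice that is an $(\cO',\cO)$-bimodule is invertible. The lattices that are $(\cO,\cO)$-bimodules are the integer powers of the radical $\fP$ of $\cO$. Consequently the $(\cO',\cO)$-bimodule lattices form a chain $I\fP^j$, $j\in\ZZ$.

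\section{An isoperimetric inequality in division algebras}

In this section $E$ is any division algebra over $K$, and $P\subseteq E$ is a finite dimensional subspace containing $1$. Let $R$ be the algebra generated by $P$. We put $P^0=K$ and $P^{-1}=0$.

\subsection{Minimal pairs}
A \emph{pair} consists of finite dimensional subspaces $X,Y\subseteq R$ with $XP\subseteq Y$. Then $X\subseteq Y$, and we call $\dim Y/X$ the \emph{defect} of the pair. For a finite dimensional $B\subseteq R$, let $\rho(B)$ be the least defect of a pair with $B\subseteq Y$. Pairs that attain it are \emph{minimal for} $B$.

\begin{lemma}\label{pairs}
Let $(X,Y)$ be minimal for $B$.
\begin{itemize}
\item[(i)] If $(X',Y')$ is minimal for $B'\supseteq B$, then so is $(X+X',Y+Y')$.
\item[(ii)] If $0\ne x\in R$, then $(xX,xY)$ is minimal for $xB$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The defects of the sum and of the intersection of the two pairs add up to $\rho(B)+\rho(B')$. The intersection has defect at least $\rho(B)$.

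(ii) Take any pair with $xB$ in its second member. Its preimage under left multiplication by $x$ is a pair with $B$ in its second member, and the defect does not increase. So $\rho(xB)\geqslant\rho(B)$. The pair $(xX,xY)$ has defect $\rho(B)$.
\end{proof}

Let $\overline B$ be the union of the spaces $Y$ over all pairs minimal for $B$. By (i) this union is directed, so $\overline B$ is a subspace, and $B\subseteq B'$ implies $\overline B\subseteq\overline{B'}$. For $B\subseteq B'$ we have $\rho(B')=\rho(B)$ exactly when $B'\subseteq\overline B$.

\begin{proposition}\label{plateau}
Let $K$ be infinite and $R$ infinite dimensional. Suppose that $\rho(P^j)=\rho(P^{j-1})$ for some $j\geqslant0$. Then there is $q$ such that the left module
\[
H_G=R^q/R^qG,
\]
where $R^q$ is the space of rows, is finite dimensional for all $G$ in a nonempty open subset of $M_q(P)$. Moreover, $R$ is PI.
\end{proposition}

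\begin{proof}
Let $(X_0,Y_0)$ be minimal for $P^j$, of defect $h$. We have $h>0$, since otherwise $Y_0$ would be a finite dimensional right ideal containing $1$. In particular $j\geqslant1$. Then $(X_0+K,Y_0)$ is a pair, and minimality gives $1\in X_0$.

Put $X_i=P^iX_0$ and $Y_i=P^iY_0$. Each of these two chains exhausts $R$. If $(X_i,Y_i)$ is minimal for $P^j$, then it is also minimal for $P^{j-1}$. For $0\neq x\in P$ the pair $(xX_i,xY_i)$ is then minimal for $xP^{j-1}\subseteq P^j$. Summing over a basis of $P$ that contains $1$ and applying Lemma~\ref{pairs}(i), we see by induction that all $(X_i,Y_i)$ are minimal for $P^j$. Hence $\dim X_{i+1}/X_i=\dim Y_{i+1}/Y_i$.

Right multiplication by elements of $P$ gives maps $X_1/X_0\to Y_1/Y_0$. They satisfy the hypothesis of Theorem~\ref{ncrank}, because for $X_0\subseteq X\subseteq X_1$ the pair $(X,Y_0+XP)$ has defect at least $h$. Thus for some $q$ the matrices $G\in M_q(P)$ with
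\[
Y_1^q=Y_0^q+X_1^qG
\]
form a nonempty open set. Call them \emph{good}. Multiplying this equality on the left by $P^i$, we find that a good $G$ maps $(X_{i+1}/X_i)^q$ onto $(Y_{i+1}/Y_i)^q$. These maps are therefore bijective. It follows that
\begin{equation}\label{strict}
y\in R^q,\quad yG\in Y_l^q\quad\Longrightarrow\quad y\in X_l^q,
\end{equation}
and that $H_G\cong Y_0^q/X_0^qG$. So $0<\dim H_G\leqslant q\dim Y_0$.

To prove that $R$ is PI, it now suffices to show that no nonzero $a\in R$ annihilates all these modules. Suppose that $a\in Y_l$ does, and fix a good $G$. The matrix $G-\tau$ is good for all but finitely many $\tau\in K$. For such $\tau$, \eqref{strict} gives $T_\tau\in M_q(X_l)$ with $T_\tau(G-\tau)=aI$. Take a nontrivial linear relation $\sum\lambda_\tau T_\tau=0$, and multiply it on the right by the product of the $G-\tau$ involved. We obtain $a\psi(G)=0$, where
\[
\psi(t)=\sum_\tau\lambda_\tau\prod_{\tau'\ne\tau}(t-\tau')\neq0 .
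\]
Thus $\psi(G)=0$, and $G-\tau$ is invertible in $M_q(R)$ for all but finitely many $\tau$. This contradicts $H_{G-\tau}\neq0$.
\end{proof}

\subsection{Counting fractions}

\begin{theorem}\label{iso}
Suppose that $R$ is not PI, or that $P$ is spanned by $1$ and two commuting algebraically independent elements. Then every finite dimensional subspace $U\subseteq E$ satisfies
\[
\dim PU\geqslant\dim U+\sqrt{\dim U/8}.
\]
\end{theorem}

\begin{proof}
Adjoining a central variable to $K$ and to $E$, we may assume that $K$ is infinite. We have $\rho(P^j)>\rho(P^{j-1})$ for all $j\geqslant0$ by Proposition~\ref{plateau}. In the first case this is immediate. In the second, a general $G$ has nonconstant determinant in the polynomial ring $R$, so $H_G$ is supported on a curve and is infinite dimensional.

Let $d=\dim U>0$ and $h=\dim PU-d$. We claim that
\begin{equation}\label{count}
2kh<d\quad\Longrightarrow\quad (k+1)^2\leqslant2d .
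\end{equation}
This forces $h>0$, and $k=\lceil d/2h\rceil-1$ then gives $d\leqslant8h^2$, as required. To prove \eqref{count} we construct a large linear family of elements and show that its generic member is a fraction whose numerator and denominator come from $U$.

Fix $k$ with $2kh<d$. Since $P^j\not\subseteq\overline{P^{j-1}}$, the condition $y_1\cdots y_j\notin\overline{P^{j-1}}$ on elements $y_1,\ldots,y_k\in P$ is open and nonempty. Choose the $y_i$ so that it holds for all $j\leqslant k$. Put $\beta_0=1$ and $\beta_j=y_1\cdots y_j$, and let $B$ be the span of $\beta_0,\ldots,\beta_k$. Adjoining each $\beta_j$ in turn increases $\rho$, so $\rho(B)=\dim B=k+1$. In other words,
\[
\dim\,(XP+B)/B\geqslant\dim X
\]
for every finite dimensional $X\subseteq R$. By Theorem~\ref{ncrank} there are $q$ and $G\in P\otimes M_q(K)$ such that right multiplication by $G$ is injective as a map $P^{2k}\otimes M_q(K)\to(R/B)\otimes M_q(K)$.

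We now replace $M_q(K)$ by a division algebra. Let $\Delta$ be the quotient division algebra of $K[s_1,\ldots,s_q][t;\sigma]$, where $\sigma$ permutes the $s_i$ cyclically. It has dimension $q^2$ over its center $K'$. The ring $E\otimes\Delta$ is an Ore localization of $E[s_1,\ldots,s_q][t;\sigma]$, hence a domain. Injectivity is an open condition, $K'$ is infinite, and $\Delta$ becomes a $q\times q$ matrix algebra over the algebraic closure of $K'$. So there is $G\in P\otimes\Delta$ for which $P^{2k}\otimes\Delta\to(R/B)\otimes\Delta$ is injective. Then the expressions
\begin{equation}\label{family}
g=\sum_{i,j=0}^k\beta_j\lambda_{ij}G^i,\qquad\lambda_{ij}\in\Delta,
\end{equation}
vanish only when all $\lambda_{ij}$ do. Indeed, reducing modulo $B\otimes\Delta$ shows that $\sum_{i\geqslant1,j}\beta_j\lambda_{ij}G^{i-1}=0$. Hence all $\lambda_{0j}$ vanish, and we can repeat the argument.

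Let the $(k+1)^2q^2$ coordinates of the $\lambda_{ij}$ be independent variables over $K'$, generating a field $K''$. Put $\Delta''=\Delta\otimes_{K'}K''$ and $U''=U\otimes\Delta''$. The ring $E\otimes\Delta''$ is again a domain. Impose on $u\in U''$ the successive conditions $Gu\in U'',\ldots,G^ku\in U''$. They ensure that $u_j=\sum_i\lambda_{ij}G^iu$ lies in $U''$. We have
\[
gu=u_0+y_1\bigl(u_1+y_2(u_2+\cdots+y_ku_k)\bigr).
\]
Impose $k$ further conditions, from the inside out, requiring that each product by a $y_j$ in this formula lie in $U''$. Each of the $2k$ conditions asks an element of $PU\otimes\Delta''$ to lie in $U''$, so it has codimension at most $hq^2$ over $K''$. As $2kh<d$, there is a nonzero $u\in U''$ with $u'=gu\in U''$.

The equality $gu=u'$ is a linear system for the coordinates of the $\lambda_{ij}$. Its coefficients lie in the field generated over $K'$ by the $2dq^2$ coordinates of $u$ and $u'$. Its solution is unique, because $E\otimes\Delta''$ is a domain and the parametrization \eqref{family} is injective. So that field is all of $K''$. Comparing transcendence degrees gives $(k+1)^2q^2\leqslant2dq^2$, which proves \eqref{count}.
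\end{proof}

\section{Fractions of degree zero}

We return to the notation of Section 2. In this section and the next, $A$ is slow and $E=Q_0$. A division algebra is called finitely generated if it is so as a division algebra over $K$.

\begin{lemma}\label{local}
Every finitely generated division subalgebra $F\subseteq E$ is finite dimensional over its center, and this center is a finitely generated field of transcendence degree at most $1$. All division subalgebras of $F$ are finitely generated.
\end{lemma}

\begin{proof}
Suppose that some $P\subseteq E$ satisfies the hypothesis of Theorem~\ref{iso}. Choose a nonzero homogeneous $b\in A$ with $W=bP\subseteq A$. Applying the theorem to $U=W^kb^{-k}$ gives
\[
\dim W^{k+1}\geqslant\dim W^k+\sqrt{\dim W^k/8}.
\]
Hence $\dim W^k\geqslant ck^2$. By Lemma~\ref{spread}, this is impossible for a slow algebra.

So every finitely generated subalgebra of $E$ is PI, and no subfield of $E$ has transcendence degree $2$. By Posner's theorem, $F$ has a finite basis over its center $Z(F)$. The structure constants, together with the coordinates of $1$ and of the generators of $F$, generate a subfield $Z_0$. The $Z_0$-span of the basis is a division algebra containing the generators, so $Z_0=Z(F)$.

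A division subalgebra $F'\subseteq F$ is PI, hence finite dimensional over $Z(F')$. The latter is a subfield of the finitely generated field $Z(F')Z(F)$, so it is finitely generated too.
\end{proof}

For a nonzero homogeneous $g\in Q$, let $E(g)$ be the union of the finitely generated division subalgebras $F\subseteq E$ with $gFg^{-1}=F$. This union is directed, so $E(g)$ is a division subalgebra.

\begin{lemma}\label{same}
If $b,b'\in A_\gamma$ are nonzero, then $b'b^{-1}\in E(b)$ and $E(b')=E(b)$.
\end{lemma}

\begin{proof}
Put $e=b'b^{-1}$ and $e_i=b^ieb^{-i}$. The products of $k$ factors, each equal to $b$ or $b'$, are the elements
\[
e_0^{\varepsilon_0}e_1^{\varepsilon_1}\cdots e_{k-1}^{\varepsilon_{k-1}}b^k,\qquad\varepsilon_i\in\{0,1\}.
\]
If no $e_k$ belonged to the division algebra $K(e_0,\ldots,e_{k-1})$, these $2^k$ elements would be linearly independent for every $k$, and $A$ would not be slow. So some $e_k$ does belong to it. Conjugating by $b$, we see that it contains all $e_i$ with $i\geqslant0$. The same argument, with the products read from the other end, shows that the $e_i$ with $i\leqslant0$ generate a finitely generated division algebra. Hence $e\in E(b)$.

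A division subalgebra containing $e$ is normalized by $b$ if and only if it is normalized by $b'=eb$. This gives $E(b)\subseteq E(b')$, and the other inclusion follows by symmetry.
\end{proof}

\begin{proposition}\label{curve}
The division algebra $E$ is finite dimensional over its center $Z$, and $Z$ is a finitely generated field of transcendence degree at most $1$ over $K$.
\end{proposition}

\begin{proof}
By Lemma~\ref{local}, it suffices to prove that $E$ is finitely generated. Consider the group generated by the letters in $Q$. Its elements of degree zero generate $E$ as a division algebra, because each $A_\gamma$ is spanned by words. Since $\Gamma$ is finitely presented, they form the normal closure of a finite set $T$. Thus a division subalgebra that contains $T$ and is normalized by all letters equals $E$.

Choose nonzero homogeneous $b_1,b_2\in A$ with $Tb_1\subseteq A$ and $b_2\in\bigcap_iAv_i$. Put $g_0=b_1b_2$ and $g_j=b_1v_jb_2$ for $1\leqslant j\leqslant m$. Let $g$ be one of these elements. Then $Tg\subseteq A$ and $v_igv_i^{-1}\in A$. By Lemma~\ref{same},
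\[
T\subseteq E(g),\qquad v_iE(g)v_i^{-1}=E(v_igv_i^{-1})=E(g).
\]
Therefore $E(g_j)=E$ for all $j$.

The degrees of the $g_j$ generate $\Gamma$, so each $v_i$ is a product of powers of the $g_j$ times an element $e_i\in E$. Let $F_{-1}$ be the division algebra generated by $T$, the $e_i$, and all group commutators of the elements $g_j^{\pm1}$. Define $F_j$ to be generated by the algebras $g_j^lF_{j-1}g_j^{-l}$, $l\in\ZZ$. By induction, $F_j$ is finitely generated: it lies in a finitely generated division algebra because $E(g_j)=E$, and Lemma~\ref{local} applies.

Also, $F_j$ is normalized by $g_0,\ldots,g_j$. Indeed, for $i<j$ the element $g_i^{\pm1}$ normalizes $F_{j-1}$, and its commutator with $g_j^l$ is a product of conjugates of elements of $F_{-1}$ by powers of $g_j$, so it lies in $F_j$. Hence $F_m$ contains $T$ and is normalized by all letters, and $F_m=E$.
\end{proof}

\section{Divisors of homogeneous elements}

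In this section we assume in addition that $Z$ has transcendence degree $1$. We shall prove that $\dim(V^k\cap A_\gamma)=O(k)$ uniformly in $\gamma$.

\subsection{A group of bimodules}
For a place $p$ of $Z$ over $K$, let $O_p\subset Z$ be its valuation ring. Conjugation by a nonzero $g\in Q_\gamma$ induces an automorphism of $Z$ that depends only on $\gamma$. So $\Gamma$ acts on places by the rule $O_{\gamma p}=gO_pg^{-1}$.

Fix a basis of $E$ over $Z$. For almost all $p$, its $O_p$-span is an Azumaya algebra. It is then a maximal order whose radical is generated by a uniformizer of $O_p$. Call this order $\cO_p$, and choose any maximal $O_p$-order $\cO_p$ at the remaining places. Let $\fP_p$ be the radical of $\cO_p$.

Let $\cP_\gamma$ be the set of families $I=(I_p)$, where $I_p\subset Q_\gamma$ is a right $O_p$-lattice and an $(\cO_{\gamma p},\cO_p)$-bimodule, and $I_p=g\cO_p$ for almost all $p$. The last condition does not depend on the choice of $0\ne g\in Q_\gamma$. For $J\in\cP_\delta$ put $(IJ)_p=I_{\delta p}J_p$. By the facts recalled in Section 2, this makes $\cP=\bigsqcup_\gamma\cP_\gamma$ a group. Each $\cP_\gamma$ is ordered by inclusion and is closed under componentwise sums.

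We identify $\cP_0$ with the free abelian group $\Div$ on the places: a divisor $F$ corresponds to the family $(\fP_p^{-F_p})$. This gives an extension
\begin{equation}\label{ext}
0\longrightarrow\Div\longrightarrow\cP\longrightarrow\Gamma\longrightarrow0,
\end{equation}
in which $\Gamma$ acts on $\Div$ by permuting the places. Put $\|F\|=\sum_p|F_p|$ and $d(I,J)=\|I^{-1}J\|$ for $I,J\in\cP_\gamma$. This metric is invariant under left and right translations.

For $0\ne g\in Q_\gamma$ define $[g]\in\cP_\gamma$ by $[g]_p=\cO_{\gamma p}\,g\,\cO_p$. Then $[gh]\subseteq[g][h]$, and $[g+g']\subseteq[g]+[g']$ whenever the terms are defined. For a fixed nonzero homogeneous $v$, the inclusions $[g][v^{-1}]^{-1}\subseteq[gv]\subseteq[g][v]$ give
\begin{equation}\label{quasi}
d([gv],[g][v])\leqslant C_v
\end{equation}
with $C_v$ independent of $g$.

\subsection{A criterion for fast growth}
Choose $x\in Z$ transcendental over $K$, and write $x=a^{-1}b$ with $a,b\in A$ homogeneous of the same degree. Put $x_i=a^{-i}xa^i\in Z$. Then
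\begin{equation}\label{tube}
(Ka+Kb)^j=a^jN_j,\qquad N_j=\prod_{i=0}^{j-1}(K+Kx_i),\qquad\dim N_j\geqslant j+1 .
\end{equation}
The inequality holds because multiplication by the transcendental element $x_j$ cannot preserve $N_j$.

\begin{lemma}\label{crit}
There are no constants $c,C$ with the following property: for every large $k$ there are words $\omega_0,\ldots,\omega_k$ of a common degree and of length at most $Ck$ such that
\[
d([\omega_{i-1}],[\omega_i])\leqslant Ck\quad(1\leqslant i\leqslant k),\qquad d([\omega_0],[\omega_0]+\cdots+[\omega_k])\geqslant ck^2 .
\]
\end{lemma}

\begin{proof}
Suppose that there are. The poles of the elements of $N_j$ are bounded by a common divisor of degree $j\,[Z:K(x)]$, and a nonzero function has as many zeros as poles. Together with \eqref{quasi}, this gives a constant $C_1$ and divisors $F^{(j)}\geqslant0$ such that
\[
\|F^{(j)}\|\leqslant C_1j,\qquad[z]\subseteq F^{(j)},\qquad d([\omega a^jz],[\omega][a]^j)\leqslant C_1j
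\]
for all nonzero $z\in N_j$ and all words $\omega$.

Put $S_i=[\omega_0]+\cdots+[\omega_i]$ and $n_i=d(S_{i-1},S_i)$. Thus $n_i$ is the norm of the positive part of $S_{i-1}^{-1}[\omega_i]$. We have $n_i\leqslant Ck$ and $\sum n_i\geqslant ck^2$. So $n_i\geqslant ck/2$ for at least $ck/2C$ indices $i$.

Let $j=\lfloor ck/5C_1\rfloor$. Suppose that a nonzero element $\omega_ia^jz$, with $z\in N_j$, lies in $\sum_{l<i}\omega_la^jN_j$. Then $[\omega_ia^jz]\subseteq S_{i-1}[a]^jF^{(j)}$, and hence $n_i\leqslant2C_1j<ck/2$. So each of the indices counted above adds a direct summand, and
\[
\dim\sum_{i=0}^k\omega_ia^jN_j\geqslant\frac{ck}{2C}\,(j+1).
\]
By \eqref{tube}, this space lies in a homogeneous component of $V^{C'k}$. Lemma~\ref{spread} now shows that $A$ is not slow, a contradiction.
\end{proof}

\begin{proposition}\label{split}
The extension \eqref{ext} splits.
\end{proposition}

\begin{proof}
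There is nothing to prove for $r\leqslant1$. In general $H^2(\Gamma,\Div)=\bigoplus_\Omega H^2(\Gamma,\ZZ[\Omega])$, where $\Omega$ runs over the orbits of places. Let $S$ be the stabilizer of a point of $\Omega$, and let $\epsilon_\Omega:\Div\to\ZZ$ be the sum of the coefficients on $\Omega$. By Poincar\'e duality for $\ZZ^r$ and Shapiro's lemma~\cite[VIII.10, III.6]{Br}, the induced map $H^2(\Gamma,\ZZ[\Omega])\to H^2(\Gamma,\ZZ)$ is identified with
\[
\textstyle H_{r-2}(S,\ZZ)=\bigwedge^{r-2}S\longrightarrow\bigwedge^{r-2}\Gamma=H_{r-2}(\Gamma,\ZZ),
\]
which is injective. So it suffices to prove that the central extension of $\Gamma$ by $\ZZ$ obtained from \eqref{ext} by $\epsilon_\Omega$ is abelian.

Suppose that it is not. Then there are letters $u,v$ such that $\epsilon_\Omega$ does not vanish on the commutator of $[u]$ and $[v]$. Put $\omega_i=u^iv^ku^{k-i}$ and $J_i=[u]^i[v]^k[u]^{k-i}$. Each $J_{i-1}^{-1}J_i$ is a sum of $k$ translates of one fixed divisor on which $\epsilon_\Omega$ is nonzero. Hence $d(J_{i-1},J_i)=O(k)$ and $|\epsilon_\Omega(J_0^{-1}J_k)|\geqslant k^2$. After reversing the numbering if necessary, we get $d(J_0,J_0+J_k)\geqslant k^2$. Since $d([\omega_i],J_i)=O(k)$ by \eqref{quasi}, this contradicts Lemma~\ref{crit}.
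\end{proof}

\subsection{Poles along an orbit}
Fix a splitting $\gamma\mapsto\cL_\gamma$ of \eqref{ext}. The \emph{pole divisor} of a nonzero $g\in Q_\gamma$ is $D(g)=\cL_\gamma^{-1}[g]\in\Div$. For $g,g'$ of the same degree and $h$ of degree $\delta$ we have
\begin{equation}\label{D}
D(g+g')\leqslant\max(D(g),D(g')),\qquad D_p(gh)\leqslant D_{\delta p}(g)+D_p(h).
\end{equation}
Choose a finite set of places $\Sigma$ and a constant $C_0$ as follows. For each letter $v$, of degree $\delta$, the numbers $D_p(v)$ and $D_{\delta p}(v^{-1})$ vanish for $p\notin\Sigma$ and have absolute value at most $C_0$ for all $p$.

A word $\omega$ and a place $p$ determine a \emph{walk}. We start at $p$ and read the letters from right to left. A letter of degree $\delta$ read at a place $p'$ moves us to $\delta p'$. For homogeneous $g$ we abbreviate $(\deg g)p$ to $g\cdot p$, so the walk ends at $\omega\cdot p$. Call $D_p(\omega)$ the \emph{weight} of the walk. Applying \eqref{D} to $v$ and $v^{-1}$ gives the following rule.

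\begin{itemize}
\item[$(*)$] Adding or removing a step at either end of a walk changes its weight by at most $C_0$. The weight does not change if the letter is read outside $\Sigma$.
\end{itemize}

Each letter of a word is read in $\Sigma$ for exactly $|\Sigma|$ starting places. So a word of length at most $k$ has $\|D(\omega)\|=O(k)$, and $D(\omega)$ is supported on the finitely many orbits that meet $\Sigma$. By \eqref{D}, the same is true of the positive part of $D(\omega^{-1})$. Lemma~\ref{crit} therefore has the following consequence.

\begin{itemize}
\item[$(**)$] One cannot have, for all large $k$, words $\omega_0,\ldots,\omega_k$ of a common degree and of length $O(k)$ such that $\|\max(0,D(\omega_0),\ldots,D(\omega_k))\|\geqslant ck^2$.
\end{itemize}

The \emph{rank} of an orbit $\Omega\cong\Gamma/S$ is the rank of the abelian group $\Gamma/S$.

\begin{lemma}\label{ranktwo}
Let $\Omega$ have rank at least $2$. There is a finite set $\Omega_0\subset\Omega$ such that every walk in $\Omega$ of positive weight starts or ends in $\Omega_0$.
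\end{lemma}

\begin{proof}
Factoring out the torsion of $\Gamma/S$ gives a map $\varphi:\Omega\to\ZZ^s$ with finite fibers such that $\varphi(g\cdot p)=\varphi(p)+\bar g$, where $\bar g$ is the image of $\deg g$. Choose letters $u,v$ with $\bar u,\bar v$ linearly independent. Only finitely many places $p$ have the property that both lines $\{u^l\cdot p\}_{l\in\ZZ}$ and $\{v^l\cdot p\}_{l\in\ZZ}$ meet $\Sigma$. Let $\Omega_0$ be the set of these places.

Suppose that a walk of positive weight has both ends outside $\Omega_0$. If the $u$-line through one of its ends meets $\Sigma$, then the $v$-line does not. In that case we prolong the walk at this end by a power of $v$, large enough that the $u$-line through the new end misses $\Sigma$. By $(*)$ the weight is unchanged. We obtain a word $w$ and a place $p$ with $D_p(w)>0$ such that the $u$-lines through $p$ and $w\cdot p$ both miss $\Sigma$.

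Put $y=u^Lwu^L$ and $p'=u^{-L}\cdot p$. Then $D_{p'}(y)>0$. The places on the walk of $y$ from $y^j\cdot p'$ have images
\[
j(2L\bar u+\bar w)+l\bar u+O(1),\qquad|l|\leqslant L,
\]
where the error depends only on $w$ and $p$. Fix $L$ so large that these walks miss $\Sigma$ for all $j\ne0$, and that $\bar y$ and $\bar v$ are linearly independent.

Now let $\omega_i=v^{k-i}y^kv^i$ for $0\leqslant i\leqslant k$. For $k/3\leqslant j\leqslant2k/3$, consider the walk of $\omega_i$ from $p_{ij}=v^{-i}y^{-j}\cdot p'$. Its initial and final runs of the letter $v$ have images of the form $\varphi(p')-j\bar y-l\bar v$ and $\varphi(p')+(k-j)\bar y+l\bar v$. They miss $\Sigma$ when $k$ is large. Among the copies of $y$, only the one that starts at $p'$ can meet $\Sigma$. Hence $D_{p_{ij}}(\omega_i)=D_{p'}(y)>0$. The places $p_{ij}$ are distinct, which contradicts $(**)$.
\end{proof}

\begin{lemma}\label{rankone}
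Let $\Omega$ have rank $1$. Then the weights of walks in $\Omega$ are bounded above.
\end{lemma}

\begin{proof}
We first show that if the weights are unbounded, then they grow linearly with the length. Two observations are needed for this.

First, $\fP_p$ is generated by a uniformizer of $O_p$ for every $p\in\Omega$. This holds for almost all places, and conjugation by $\cL_\gamma$ carries the property from $p$ to $\gamma p$.

Second, the kernel $\Gamma_0$ of the action of $\Gamma$ on $Z$ has finite index in the stabilizer $S$. Indeed, let $n$ be the common degree over $K$ of the residue fields of the places in $\Omega$. For $\gamma\in S$, the automorphism $\sigma$ induced by $n!\gamma$ acts trivially on all these residue fields. So $\sigma(z)-z$ vanishes at infinitely many places for each $z\in Z$, and $\sigma$ is the identity.

For $0\ne g\in Q_\delta$ and a left $\cO_{\delta p}$-lattice $\Lambda\subset E$, put
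\[
g^*\Lambda=(\cL_\delta)_p^{-1}\,\Lambda\,g .
\]
This is a left $\cO_p$-lattice in $E$. The operation preserves sums, $(gh)^*=h^*g^*$, and $g^*\cO_{\delta p}\subseteq\fP_p^{-j}$ if and only if $D_p(g)\leqslant j$. If $g=\sum g_iz_i$ with $g_i\in Q_\delta$ and $z_i\in O_p$, then $g^*\Lambda\subseteq\sum g_i^*\Lambda$.

Let $\Sigma'=\Sigma\cap\Omega$. An \emph{excursion} is a nonempty walk whose two ends lie in $\Sigma'$ and whose intermediate places do not. By $(*)$ its weight is at most $C_0$. We claim that for $p,p'\in\Sigma'$ there are finitely many excursions $w_i$ from $p$ to $p'$ such that
\begin{equation}\label{finite}
w^*\Lambda\subseteq\sum_iw_i^*\Lambda
\end{equation}
for every excursion $w$ from $p$ to $p'$ and every left $\cO_{p'}$-lattice $\Lambda$.

The degrees of these excursions lie in one coset of $S$, hence in finitely many cosets of $\Gamma_0$. Consider those in one coset $\delta+\Gamma_0$, and let $\deg w=\delta+\gamma$. By the Skolem--Noether theorem there is a nonzero $t\in Q_\gamma$ commuting with $E$. Multiplying it by a power of a uniformizer, we arrange that $(\cL_\gamma)_{p'}=t\cO_{p'}$. Then $t^*\Lambda=\Lambda$, so $w^*=(t^{-1}w)^*$. The elements $t^{-1}w$ lie in $Q_\delta$ and have $D_p\leqslant C_0$, so they belong to a single $O_p$-lattice. Finitely many of them generate their $O_p$-span, and this proves \eqref{finite}.

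Fix such finite sets of excursions for all $p,p'\in\Sigma'$. Define increasing chains of lattices by
\[
\Lambda_p^{(0)}=\cO_p,\qquad\Lambda_p^{(k+1)}=\cO_p+\sum_{p'\in\Sigma'}\ \sum_{w_i:\,p\to p'}w_i^*\Lambda_{p'}^{(k)} .
\]
Suppose that at some step none of them changes. Then \eqref{finite} shows that every walk $\omega$ from $p\in\Sigma'$ to $p'\in\Sigma'$ has $\omega^*\cO_{p'}\subseteq\Lambda_p^{(k)}$, for this fixed $k$. The weights of these walks are bounded above, and by $(*)$ so are the weights of all walks in $\Omega$.

Otherwise the $O_p$-lengths of the modules $\Lambda_p^{(k)}/\cO_p$ add up to at least $k$, for every $k$. The length of $\fP_p^{-j}/\cO_p$ is $j\,[E:Z]$. So some concatenation $w$ of at most $k$ of the chosen excursions, starting at some $p\in\Sigma'$, has $D_p(w)\geqslant ck$. The length of $w$ is $O(k)$.

Choose a letter $u$ whose degree has infinite order in $\Gamma/S$, and put $\omega_i=u^{k-i}wu^i$ for $0\leqslant i\leqslant k$. A run of the letter $u$ meets $\Sigma$ at most $|\Sigma|$ times. So the walk of $\omega_i$ from $u^{-i}\cdot p$ has weight at least $ck-2C_0|\Sigma|$. The places $u^{-i}\cdot p$ are distinct, which contradicts $(**)$.
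\end{proof}

\begin{proposition}\label{linear}
We have $\dim(V^k\cap A_\gamma)=O(k)$ uniformly in $\gamma$.
\end{proposition}

\begin{proof}
Suppose that $W=V^k\cap A_\gamma$ is nonzero. Let $F$ be the maximum of $0$ and the divisors $D(\omega)$, over all words $\omega$ of degree $\gamma$ and length at most $k$. It is supported on the orbits that meet $\Sigma$, and its coefficients are at most $C_0k$. We check that each of these orbits contributes $O(k)$ to $\|F\|$.

This is clear for a finite orbit. In an orbit of rank $1$, only $O(k)$ places are within $k$ steps of $\Sigma$, and the coefficients are bounded by Lemma~\ref{rankone}. In an orbit of higher rank, $F$ is supported on $\Omega_0\cup(-\gamma)\Omega_0$ by Lemma~\ref{ranktwo}.

Fix one of the words, $\omega_0$. By \eqref{D}, every $e\in\omega_0^{-1}W$ lies in $\fP_p^{-F'_p}$ for all $p$, where
\[
F'_p=F_p+\max\bigl(0,D_{\gamma p}(\omega_0^{-1})\bigr).
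\]
The divisor $F'$ is supported on the same orbits, and $\|F'\|=O(k)$. The space $\bigcap_p\cO_p$ is finite dimensional, because the coordinates of its elements in our basis have poles bounded by a fixed divisor. Raising the allowed pole order at $p$ by one adds at most $[E:Z]\deg p$ to the dimension, where $\deg p$ is the degree of the residue field over $K$. This number is constant on each orbit. Hence $\dim W=O(k)$.
\end{proof}

\section{The gap theorem}

\begin{theorem}\label{main}
Let $K$ be any field, and let $A$ be a finitely generated $\ZZ^r$-graded domain over $K$ whose support generates $\ZZ^r$. Then its growth function satisfies exactly one of the following:
\begin{itemize}
\item[(a)] $f(k)\asymp k^r$;
\item[(b)] $f(k)\asymp k^{r+1}$;
\item[(c)] $f(k)\geqslant ck^{r+2}$ for some $c>0$ and all $k$.
\end{itemize}
In case {\rm(a)} the homogeneous fractions of degree zero form a finite dimensional division algebra over $K$. In case {\rm(b)} they form a finite dimensional central division algebra over a function field in one variable over $K$.
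\end{theorem}

\begin{proof}
If (c) fails, then $A$ is slow and Proposition~\ref{curve} applies. If $Z$ is algebraic over $K$, then $E$ is finite dimensional, and $\dim A_\gamma\leqslant\dim E$ for all $\gamma$. This gives the upper bound in (a), and Lemma~\ref{spread} with $s=0$ gives the lower bound.

If $Z$ has transcendence degree $1$, the upper bound in (b) follows from Proposition~\ref{linear}. The lower bound follows from \eqref{tube} and Lemma~\ref{spread} with $s=1$.
\end{proof}

\begin{corollary}
Let $A$ be a domain, not necessarily finitely generated, graded by an abelian group. Suppose that its support generates a subgroup of finite rank $r$. Then
\[
\GK A\in\{r,\,r+1\}\cup[r+2,\infty].
\]
\end{corollary}

\begin{proof}
We may assume that the support generates the group, and we may factor out the torsion. Then $A$ is the directed union of finitely generated graded subalgebras whose supports generate groups isomorphic to $\ZZ^r$. Theorem~\ref{main} applies to each of them, and the displayed set is closed under suprema.
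\end{proof}

\begin{corollary}
No domain with a nontrivial $\ZZ$-grading has Gelfand--Kirillov dimension strictly between $2$ and $3$. If such a domain is finitely generated and has dimension less than $3$, then its growth is at most quadratic. This applies in particular to $R[t;\sigma]$ and $R[t,t^{-1};\sigma]$ for every domain $R$ and every $K$-automorphism $\sigma$ of $R$.
\end{corollary}

Polynomial rings show that the values $r$, $r+1$ and $r+2$ all occur. In each of the examples below, the fractions of degree zero form a rational function field in one variable, and yet case (c) holds. They illustrate the three ways of accumulating poles that Section 5 rules out for slow algebras.

\smallskip
{\bf Example 1}. Let $A$ be the group algebra of the integral Heisenberg group, graded by its abelianization $\ZZ^2$. Here $E=K(z)$, where $z$ is the commutator of the two generators. Every place is fixed and $z$ has a pole, so the extension \eqref{ext} does not split. The growth is $k^4$.

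\smallskip
{\bf Example 2}. Let $K$ have characteristic zero, and let $\alpha_1,\alpha_2\in K$ be linearly independent over $\mathbb Q$. Take commuting variables $t_1,t_2$ with $t_ix=(x+\alpha_i)t_i$, and let $A$ be generated by $t_1$, $t_2$ and $x^{-1}t_1$. The place $x=0$ has an orbit of rank $2$. The component of degree $(k+1,k)$ contains the $(k+1)^2$ independent words
\[
(x+i\alpha_1+j\alpha_2)^{-1}t_1^{k+1}t_2^k,\qquad0\leqslant i,j\leqslant k .
\]
All their poles are simple, but there are too many of them, as in the proof of Lemma~\ref{ranktwo}.

\smallskip
{\bf Example 3}. In characteristic zero, let $A$ be generated by $x^{\pm1}$ and $t^{\pm1}$ inside $K(x)[t,t^{-1};\sigma]$, where $\sigma(x)=x+1$. It is $\ZZ$-graded, and the place $x=0$ has an orbit of rank $1$. The words
\[
t^ix^{-l}t^{j-i}=(x+i)^{-l}t^j,\qquad1\leqslant i,j,l\leqslant k,
\]
are independent, so the growth is at least cubic. Here poles of linearly growing order occur at linearly many places, as in the proof of Lemma~\ref{rankone}.

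\end{document}
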